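\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Stream Frequency Over Mergeable Summaries:\\ The $\ell_2$ Guarantee Forces Linear Sketching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Frequency measurements are often taken at many sites and then combined, so their summaries must be \emph{mergeable}. Linear sketches are mergeable, but they also support deletions, which such measurements do not need. With error proportional to the stream length, smaller mergeable summaries exist. With the stronger $\ell_2$ guarantee, smaller summaries are known for a single stream.

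We prove that these two savings cannot be combined. Every mergeable summary that finds the $\ell_2$ heavy hitters among $n$ insertions needs $\Omega(\eps^{-2}\log^2 n)$ bits, for $\eps\ge n^{-1/2+\Omega(1)}$. Thus Count Sketch is optimal, and for constant $\eps$ merging costs quadratically more space than streaming. For merge trees of depth $D$, the exact cost is $\Theta(\eps^{-2}\log n\log D)$ bits. We also prove a general structure theorem. Up to a flat perturbation of the input, of constant relative $\ell_2$ norm, \emph{any} mergeable summary of $S$ bits can be simulated, on inputs of polynomially smaller dimension, by a linear sketch with $O(1+S/\log n)$ rows.
\end{abstract}

\section{Introduction}

Network monitors and database engines keep compact summaries of item frequencies. The data seldom arrives at one place. Routers send their summaries to a controller, workers combine partial results, and an interval query is answered by combining the summaries of shorter intervals. Ben Basat, Friedman and Shahout~\cite{BFS} build their interval structure HIT from a tree of merged tables, and they discuss the accuracy that is lost when the structures of many sites are combined. The underlying question is how much space the ability to merge costs.

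Let $f$ be the frequency vector of at most $n$ insertions from a universe of size $n$. For the error $\eps\|f\|_1$ studied in~\cite{BFS}, merging is free. The Misra--Gries summary~\cite{MG} takes $O(\eps^{-1}\log n)$ bits and is mergeable~\cite{ACH}, whereas supporting deletions takes $\Omega(\eps^{-1}\log^2n)$ bits~\cite{JST}.

The error $\eps\|f\|_2$ is much stronger, since it exposes an item that appears about $\sqrt n$ times among $n$ singletons. It was brought to interval queries in~\cite{Ivkin}. Count Sketch~\cite{CCF} achieves it with $O(\eps^{-2}\log^2n)$ bits, and is mergeable because it is linear. On a single stream, BPTree~\cite{BPTree} finds the heavy items with only $O(\eps^{-2}\log\eps^{-1}\log n)$ bits. However, BPTree learns an identifier bit by bit, and two copies of it cannot be combined. One may therefore hope for an $\ell_2$ analogue of Misra--Gries, both mergeable and smaller than Count Sketch. We show that none exists.

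\subsection*{Contributions}

Our first contribution is the exact space complexity of mergeable $\ell_2$ heavy hitters (Theorem~\ref{thm:hh}). It is $\Theta(\eps^{-2}\log^2n)$ bits in general, and $\Theta(\eps^{-2}\log n\log D)$ bits when merge trees have depth at most $D$. The lower bound holds at constant failure probability, with free shared randomness and unlimited computation. To our knowledge, the only earlier lower bounds for general mergeable summaries for this problem were those inherited from a single stream. Table~\ref{tbl:cmp} compares the results.

Our second contribution is not tied to any query. We turn an arbitrary mergeable summary into a linear sketch that reproduces the summary's \emph{state} on a perturbed input (Theorem~\ref{thm:linear}). The sketch has $O(1+S/\log n)$ rows, which is the number of machine words in the summary. Earlier theorems of this kind start from an algorithm that supports deletions. Ours starts from one that only inserts and merges.

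Both results follow from one reduction (Theorem~\ref{thm:lin}). We hide a signal among noise items at many sites, with at most one signal element per site. A site can hold evidence about an item in two ways. It can remember a few elements sharply, as a sample does, or be slightly affected by all of them, as a signed counter is. We show that merging destroys sharp evidence, while diffuse evidence must be paid for at each of $\Theta(\log n)$ time scales. What survives is linear in the signal and has low dimension.

\begin{table}[t]
\centering\small
\begin{tabular}{|l|l|l|}
\hline
Result & Bits & Setting\\ \hline\hline
Count Sketch~\cite{CCF} & $O(\eps^{-2}\log^2n)$ & mergeable, allows deletions\\
BPTree~\cite{BPTree} & $O(\eps^{-2}\log\eps^{-1}\log n)$ & one stream of insertions\\
Rounded counters (\cite{JW}, Theorem~\ref{thm:round}) & $O(\eps^{-2}\log n\log D)$ & mergeable, depth $D$\\ \hline
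Lower bound~\cite{JST} & $\Omega(\eps^{-2}\log^2n)$ & requires deletions\\
Lower bound~\cite{KPW} & $\Omega(\eps^{-2}\log n)$ & one stream of insertions\\ \hline
\textbf{Theorem~\ref{thm:hh}} & $\Omega(\eps^{-2}\log^2n)$ & mergeable, insertions only\\
\textbf{Theorem~\ref{thm:hh}} & $\Omega(\eps^{-2}\log n\log D)$ & the same, depth $D$\\ \hline
\end{tabular}
\caption{Space for $\ell_2$ heavy hitters at constant failure probability, for $\eps\ge n^{-1/2+\Omega(1)}$.}
\label{tbl:cmp}
\end{table}

\paragraph{Paper roadmap}
Section~\ref{sec:related} covers earlier work and Section~\ref{sec:prelim} defines the model. Section~\ref{sec:straw} gives a simple baseline, which turns out to be optimal. Section~\ref{sec:planted} contains the reduction, and Section~\ref{sec:main} derives the two main theorems from it. Applications appear in Section~\ref{sec:ext} and open questions in Section~\ref{sec:disc}.

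\section{Related Work}\label{sec:related}

Agarwal et al.~\cite{ACH} formalized mergeable summaries. Feldman et al.~\cite{MUD} studied a similar model. They showed that deterministic streaming algorithms for symmetric total functions can be made mergeable at a quadratic cost in space, and they separated the two models on specially constructed problems.

Count Sketch was first improved on insertion-only streams in~\cite{BCIW}, and then in~\cite{BPTree}. The best published bounds for $\ell_2$ heavy hitters over sliding windows appear in~\cite{FSW}. The lower bound of Jowhari, Sa\u{g}lam and Tardos~\cite{JST} covers linear sketches, but its proof subtracts parts of the input, which a mergeable summary cannot do. Jayaram and Woodruff~\cite{JW} showed that randomized rounding shortens Count Sketch counters in networks of small diameter. Our baseline is their idea.

Li, Nguyen and Woodruff~\cite{LNW} proved that algorithms supporting deletions can be replaced by linear sketches, provided that they work on extremely long streams. Kallaugher and Price~\cite{KP} showed that some such condition is needed in general. Jiang, Liu and Yu~\cite{JLY} obtained a version for streams of polynomial length.

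We borrow several ideas. Adding up information over time scales is due to Braverman, Garg and Woodruff~\cite{BGW} and to Braverman and Zamir~\cite{BZ}; see also~\cite{SWZ}. Our Step~1 is their argument. BPTree shows that this argument alone cannot give our bound. Bounding the total sensitivity of a message by its length is familiar from distributed estimation~\cite{BHO}, and viewing a sketch as a channel of limited capacity is familiar from sparse recovery~\cite{PW}. Our Step~3 conditions on a few samples in order to remove correlation, in the spirit of~\cite{RT}.

\section{Preliminaries}\label{sec:prelim}

A \emph{mergeable summary} of $S$ bits has states in $\{0,1\}^S$ and supports three operations:
\begin{itemize}
\item $\textsc{Leaf}(x)$ returns a state for one element $x\in[n]$, or for the empty data set.
\item $\textsc{Merge}(M,M')$ returns a state for the union of two data sets.
\item $\textsc{Query}(M)$ returns an answer.
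\end{itemize}
Each operation may use fresh coins and a shared random string $\omega$, which is not counted as space. Inserting an element means merging with a leaf. An input is a binary \emph{merge tree} with at most $n$ leaves, chosen independently of the summary's randomness. Its frequency vector $f$ counts the leaves that carry each item. As in~\cite{ACH}, an operation does not know how its result will be merged later. On larger trees the operations still return states, but nothing is promised.

\begin{definition}
A summary solves \emph{$\eps$-HeavyHitters} if, for every merge tree, with probability at least $2/3$ the query at the root returns a list of at most $4/\eps^2$ items that contains every $x$ with $f_x\ge\eps\|f\|_2$. It solves the problem \emph{at depth $D$} if this holds for all trees of depth at most $D$.
\end{definition}

A \emph{linear sketch} with $m$ rows consists of a random real $m\times d$ matrix and a randomized decoder. The decoder sees the randomness that generated the matrix, and the product of the matrix with the input.

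We write $\log$ for $\log_2$, measure information in nats, and let $\avg_x$ denote the average over $x\in[n]$. For a distribution $P$ and a function $\varphi$, the signed measure with density $\varphi$ with respect to $P$ is $\varphi P$. Its total mass in absolute value is $\|\varphi P\|_1$. Let $\kappa(s)=s\ln s-s+1$. This function is convex, and for $s\ge0$
\begin{equation}\label{eq:kappa}
(s-2)_+\le\kappa(s),\qquad (\min(s,2)-1)^2\le4\kappa(s),\qquad \kappa(s)\le(s-1)^2 .
\end{equation}
The first inequality follows from the tangent at $s=e$, and the second from $\kappa''\ge1/2$ on $(0,2]$. Table~\ref{tbl:sym} lists the main symbols.

\begin{table}[t]
\centering\small
\begin{tabular}{|c|l|}
\hline
Symbol & Meaning\\ \hline
$n$ & universe size, and bound on the number of leaves\\
$S$, $\omega$ & size of the summary in bits, and its shared randomness\\
$r$, $w$ & number of sites, and number of sites in a group\\
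$N$, $H$ & expected number of noise elements at a site, and its number of rounds\\
$J$ & number of time scales\\
$p$ & the planted signal\\
$\Lambda$ & a power of two, polynomially related to $n$\\ \hline
\end{tabular}
\caption{List of symbols.}\label{tbl:sym}
\end{table}

We need two elementary lemmas.

\begin{lemma}\label{lem:poi}
Let $\xi_1,\dots,\xi_n$ be independent Poisson variables with mean $\nu$, let $Y$ be a discrete random variable, and put $R_x=\E[\xi_x\mid Y]/\nu$. Then $\nu\sum_x\E\kappa(R_x)\le I(Y;\xi)$.
\end{lemma}
\begin{proof}
Fix a value of $Y$. Apply the Donsker--Varadhan inequality with the test function $\sum_xa_x\xi_x$. It shows that the divergence of the posterior of $\xi$ from its prior is at least $\nu\sum_x(a_xR_x-e^{a_x}+1)$. The supremum over $a$ is $\nu\sum_x\kappa(R_x)$. Now average over $Y$.
\end{proof}

\begin{lemma}\label{lem:mart}
Let $X\ge0$ have mean $\mu>0$, and let $X_j=\E[X\mid\mathcal F_j]$ for a filtration $(\mathcal F_j)$. Then
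\[\sum_j\big(\E|X_{j+1}-X_j|\big)^2\le2\mu^2\ln(\E X^2/\mu^2).\]
\end{lemma}
\begin{proof}
Each $X_j/\mu$ is a probability density. Let $L_j=\E[(X_j/\mu)\ln(X_j/\mu)]$. By the martingale property, $L_{j+1}-L_j$ is the divergence of $X_{j+1}/\mu$ from $X_j/\mu$. By Pinsker's inequality it is at least $(\E|X_{j+1}-X_j|)^2/(2\mu^2)$. Finally, Jensen's inequality gives $0\le L_j\le\ln(\E X^2/\mu^2)$.
\end{proof}

\section{Strawman Algorithm}\label{sec:straw}

The baseline is Count Sketch with the rounding of~\cite{JW}. It has $O(\log n)$ independent rows of $t=\lceil10^4/\eps^2\rceil$ counters. In each row, pairwise independent hash functions give every item a counter and a sign. A merge adds corresponding counters. It then rounds each sum, at random and without bias, to an adjacent integer with $b$ significant bits. We take the least $b$ with $\alpha:=4^{-b}\le1/(10^4D)$. The estimate for $x$ is the median of its signed counters, and a query lists the $\lfloor4/\eps^2\rfloor$ items with the largest estimates.

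\begin{theorem}\label{thm:round}
For $D\ge\log n$, this summary solves $\eps$-HeavyHitters at depth $D$ with $O(\eps^{-2}\log n\log D)$ bits.
\end{theorem}
\begin{proof}
Counters have magnitude at most $n2^D$, so each takes $O(\log D)$ bits in floating point.

Fix $x$ and a row. At a node $u$ with frequency vector $f^u$, let $C_u$ be the unrounded counter of $x$. Let $V_u$ be the mean squared difference between the stored counter and $C_u$. Rounding a value $y$ adds an unbiased error of variance at most $\alpha y^2$. So if $u$ has children $u'$ and $u''$, then
\[V_u\le(1+\alpha)(V_{u'}+V_{u''})+\alpha\E C_u^2,\qquad \E C_u^2\le(f^u_x)^2+\|f^u\|_2^2/t .\]
Nodes of equal depth hold disjoint data, and frequencies are nonnegative. Their values of $\E C_u^2$ therefore sum to at most $f_x^2+\|f\|_2^2/t$. Hence $V_{\rm root}\le\alpha D(1+\alpha)^D(f_x^2+\|f\|_2^2/t)$.

Hash collisions add a variance of at most $\|f\|_2^2/t$. The row thus has mean squared error at most $(f_x^2+\eps^2\|f\|_2^2)/5000$. By Chebyshev's inequality and the median, with high probability every $x$ is estimated within $0.1(f_x+\eps\|f\|_2)$. A heavy item then has estimate at least $0.8\eps\|f\|_2$. Any item with such an estimate has frequency above $0.6\eps\|f\|_2$, and fewer than $3/\eps^2$ items do.
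\end{proof}

\section{The Planted Signal Experiment}\label{sec:planted}

Both main results analyze a summary on one family of random merge trees. We define the family, state what any summary retains about it, and then prove that statement.

\subsection{The Experiment}

Let $\Lambda$ be a power of two. There are $r=\Lambda^{20}$ \emph{sites}, which receive independent inputs. A site starts from an empty leaf and runs for $H$ \emph{rounds}. In each round, each item appears a Poisson number of times with mean $N/(nH)$, independently. We call these elements \emph{noise}.

A \emph{signal} is a vector $p\in\R^n_{\ge0}$ with $\|p\|_1\le1/8$. Each site receives at most one additional element, which equals $x$ with probability $p_x$. It is placed in a uniformly random round of a set $\mathcal T$, to be chosen below.

The elements of a round are sorted and combined by a balanced tree, and the result is merged into the site's running state. The final states of the sites are combined by a complete binary tree. This tree divides the sites into \emph{groups} of $w=\Lambda^9$, and each group is reduced to a single state on the way to the root.

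Let $z^0$ be the frequency vector of all the noise. Its entries are independent Poisson variables with mean $rN/n$. Suppose that $N\ge1$ and $rN\le n/10$. Then $\|z^0\|_2^2$ has mean at most $1.1rN$ and variance $O(rN)$. So, with probability $1-o(1)$,
\begin{equation}\label{eq:typ}
\begin{gathered}
\|z^0\|_2\le1.2\sqrt{rN},\qquad\|z^0\|_\infty\le\log n,\\
\text{and the tree has at most $n$ leaves and depth at most $H+2\log n+1$.}
\end{gathered}
\end{equation}

\subsection{A Reduction to Diffuse Evidence}

\begin{theorem}\label{thm:lin}
Fix a mergeable summary of $S$ bits. Suppose that $1\le N\le n\le\Lambda^{O(1)}$ and $rS/N\le\Lambda$. Let $H\le\Lambda^2$ be a power of two, and let $1\le J<\log H$ be an integer. Then there is a set of rounds $\mathcal T$, not depending on $\omega$, with the following property.

For every $\omega$ and every site $c$, there are a distribution $P_c$ on a finite set, each point of which specifies a state, and a function $v^c$ from this set to $[-3,3]^n$ with mean zero, such that:
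\begin{enumerate}
\item[(a)] $\E_\omega\avg_x\E_{P_c}(v^c_x)^2\le32S/(JN)$.
\item[(b)] For every signal $p$ and every fixed $k\ge2$, we have $(\E_{P_c}|\ip{v^c}{p}|^k)^{1/k}=O(\sqrt{2^J/H})$.
\item[(c)] In the \emph{linear experiment}, each site $c$ independently draws its final state from $Q_c=(1+\ip{v^c}{p})P_c$, and these states are merged as before. Let $p$ be a random signal, independent of $\omega$, with $\E p_x\le1/n$ for all $x$. Given $(\omega,p)$, consider the total variation distance between the root states of the planted and the linear experiment. Its expectation is $o(1)$ as $\Lambda\to\infty$.
\end{enumerate}
\end{theorem}

The factor $1/J$ in (a) is the gain. It is false for the full state of a site, since a sample of the input can be more informative. Part (c) says that this extra information does not reach the root.

\subsection{Theoretical Analysis}

We prove Theorem~\ref{thm:lin} in four steps. Unless a signal is mentioned, probabilities refer to the experiment with $p=0$.

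\paragraph{Step 1: a time scale with little information.}
Let $M_t$ be a site's state after round $t$. Let $X_t$ consist of the input and the fresh coins of round $t$. For $\ell\in\{1,2,4,\dots,2^{J-1}\}$ and $t\ge2\ell$, define
\[I(t,\ell)=I\big(M_t;X_{(t-2\ell,\,t-\ell]}\mid M_{t-2\ell},\omega\big).\]
The rounds are independent, so conditioning on $X_{\le t-2\ell}$ in place of $M_{t-2\ell}$ gives the same value. For fixed $t$, the intervals $(t-2\ell,t-\ell]$ are disjoint. The chain rule thus gives $\sum_\ell I(t,\ell)\le S$.

Hence some $\ell$ satisfies $\sum_{t=2\ell}^{H-1}I(t,\ell)\le HS/J$. This sum has $2\ell B\ge H/2$ terms, where $B=H/(2\ell)-1$. Splitting it by the residue of $t$, we find $a\in\{0,\dots,2\ell-1\}$ with
\begin{equation}\label{eq:scale}
\frac1B\sum_{b=1}^BI(a+2\ell b,\ell)\le\frac{2S}{J}.
\end{equation}
\emph{Block} $b\in[B]$ consists of the rounds in $(a+2\ell(b-1),\,a+2\ell b]$. Let $\mathcal T$ be the union of the first halves of the blocks. Note that $H/2^{J+1}\le B\le H$.

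\paragraph{Step 2: diffuse and sharp evidence.}
Fix $\omega$. Put $K_b=M_{a+2\ell b}$, and call $\Pi=(K_0,\dots,K_B,M_H)$ the \emph{transcript} of the site. Let $P$ be its law. Let $\xi_{b,x}$ count the noise copies of $x$ in the first half of block $b$. This variable is Poisson with mean $\nu=N\ell/(nH)$, and
\begin{equation}\label{eq:mass}
nB\nu\ge N/4 .
\end{equation}

Adding a copy of $x$ to a random round of that half-block multiplies the probability of every input by $\xi_{b,x}/\nu$. It therefore multiplies the probability of a transcript by $R_{b,x}=\E[\xi_{b,x}\mid\Pi]/\nu$. Under the signal $p$, the transcript has law
\[(1+\ip up)P,\qquad\text{where}\quad u_x=\frac1B\sum_b(R_{b,x}-1).\]
The states form a Markov chain, so $R_{b,x}=\E[\xi_{b,x}\mid K_{b-1},K_b]/\nu$. Writing $\E_b$ for expectation given $K_0,\dots,K_{b-1}$, we have $\E_bR_{b,x}=1$. Lemma~\ref{lem:poi}, applied given $K_{b-1}$, yields
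\begin{equation}\label{eq:info}
\nu\sum_x\E\kappa(R_{b,x})\le I\big(K_b;(\xi_{b,x})_x\mid K_{b-1}\big)\le S .
\end{equation}
The middle term, averaged over $\omega$, is at most $I(a+2\ell b,\ell)$.

We cut each ratio at $2$. Define
\begin{gather*}
v_x=\frac1B\sum_b\big(\min(R_{b,x},2)-\E_b\min(R_{b,x},2)\big),\\
\chi^+_x=\frac1B\sum_b(R_{b,x}-2)_+,\qquad\chi^-_x=\frac1B\sum_b\E_b(R_{b,x}-2)_+ .
\end{gather*}
Then $u=v+\chi$ with $\chi=\chi^+-\chi^-$. We call $v$ the \emph{diffuse} part and $\chi$ the \emph{sharp} part.

The summands of $v_x$ are martingale differences with values in $[-1,2]$. They are orthogonal, and by~\eqref{eq:kappa} their variances are at most $4\E\kappa(R_{b,x})$. From~\eqref{eq:scale}, \eqref{eq:mass} and~\eqref{eq:info} we get
\begin{equation}\label{eq:diffuse}
\E_\omega\avg_x\E v_x^2\le\frac{4}{nB\nu}\cdot\frac{2S}{J}\le\frac{32S}{JN}.
\end{equation}
By Azuma's inequality, $\ip vp$ has $L^k$ norm $O(B^{-1/2})$ for every signal $p$ and fixed $k$.

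The sharp part has small mass. Put $\theta=4HS/N$, so that $r\theta\le4\Lambda^3$. By~\eqref{eq:kappa}, \eqref{eq:mass} and~\eqref{eq:info}, for every $\omega$,
\begin{equation}\label{eq:sharp}
\avg_x\E\chi^\pm_x\le\frac{S}{n\nu}\le\theta,\qquad\E(\chi_x^\pm)^2\le\max_b\E R_{b,x}^2\le1+\frac1\nu .
\end{equation}

\paragraph{Step 3: what a group retains of one site.}
Let $\Pi_1,\dots,\Pi_w$ be the transcripts in a group, and let $Y$ be the merged state of the group. The transcripts are independent, so
\begin{equation}\label{eq:group}
\sum_{c=1}^wI(Y;\Pi_c)\le S .
\end{equation}
Fix a position $c$ in the group. Given $\Pi_c$, draw the other transcripts afresh from $P$ and merge the group. Repeat this independently to obtain $Y^{(1)},Y^{(2)},\dots$, and put $Z_j=(Y^{(1)},\dots,Y^{(j)})$.

Take $x$ uniform in $[n]$. Apply Lemma~\ref{lem:mart} to $\theta+\chi_x^+$ and to $\theta+\chi_x^-$, with the filtration generated by $(x,Z_j)$. By~\eqref{eq:sharp}, both variables have mean in $[\theta,2\theta]$. The logarithm in the lemma is $O(\log n)$, since $1/\nu\le nH$ and $1/\theta\le n$. So there is $j<\Lambda^7$, depending only on $\omega$ and $c$, with
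\begin{equation}\label{eq:forget}
\avg_x\E\big|\E[\chi_x\mid Z_{j+1}]-\E[\chi_x\mid Z_j]\big|=O\Big(\theta\sqrt{\log n/\Lambda^7}\Big).
\end{equation}

Write $Z=Z_j$, and let $P_c$ be the law of $(\Pi_c,Z)$. A point of this space specifies the state $M_H$. We use the same $P_c$ for position $c$ of every group. Decompose $u=v^c+\tau^c+e^c$, where
\[v^c=v-\E[v\mid Z],\qquad\tau^c=\E[u\mid Z],\qquad e^c=\chi-\E[\chi\mid Z].\]
All three have mean zero. The entries of $v^c$ lie in $[-3,3]$, and those of $\tau^c$ are at least $-1$. Subtracting a conditional expectation does not increase the $L^2$ norm, and it at most doubles the $L^k$ norm. So Step~2 proves (a) and (b).

The term $\tau^c$ carries little information. Put $\xi_x=\sum_b\xi_{b,x}$. Then $1+\tau^c_x=\E[\xi_x\mid Z]/(B\nu)$. The $Y^{(i)}$ are independent given $\Pi_c$, so $I(Z;\xi)\le I(Z;\Pi_c)\le\Lambda^7I(Y;\Pi_c)$. Lemma~\ref{lem:poi}, \eqref{eq:mass} and~\eqref{eq:group} give
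\begin{equation}\label{eq:tau}
\sum_{c=1}^w\avg_x\E\kappa(1+\tau_x^c)\le\frac{4\Lambda^7S}{N}\le4\Lambda^{-12}.
\end{equation}

\paragraph{Step 4: removing $\tau^c$ and $e^c$.}
Given $(\omega,p)$, consider three laws for site $c$:
\[G_c=(1+\ip up)P_c,\qquad\widetilde Q_c=(1+\ip{v^c+\tau^c}{p})P_c,\qquad Q_c=(1+\ip{v^c}{p})P_c .\]
They are probability distributions because $\|p\|_1\le1/8$. The first is the law in the planted experiment, with $Z$ generated from the transcript as in Step~3. The last is the law in the linear experiment. We will use repeatedly that $\E_p\sum_xp_x\varphi_x\le\avg_x\varphi_x$ for every nonnegative $\varphi$ that does not depend on $p$.

\emph{From $\widetilde Q_c$ to $Q_c$.} Put $q=1+\ip{v^c}p\ge5/8$. Then $1+\ip{\tau^c}p/q$ is a convex combination of $1$ and the numbers $1+\tau^c_x$, where the latter have weights $p_x/q$. By convexity,
\[\KL(\widetilde Q_c\|Q_c)=\E\big[q\,\kappa(1+\ip{\tau^c}p/q)\big]\le\sum_xp_x\E\kappa(1+\tau_x^c).\]
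There are $r/w=\Lambda^{11}$ groups. By~\eqref{eq:tau}, the expected total divergence over all sites is at most $4/\Lambda$. By Pinsker's inequality, replacing every $\widetilde Q_c$ by $Q_c$ costs $o(1)$ in expected total variation.

\emph{From $G_c$ to $\widetilde Q_c$.} Here we compare only the merged states of the groups. For one group, define
\[\Theta=\sum_{c=1}^w\|\ip{e^c}pP_c\|_1,\qquad\Phi=\sum_{c=1}^w\big(\KL(\widetilde Q_c\|Q_c)+\KL(Q_c\|P_c)\big).\]
These numbers depend on $(\omega,p)$ and are the same for all groups. By~\eqref{eq:sharp}, $\E\Theta\le4w\theta=O(\Lambda^{-8})$. By~\eqref{eq:kappa},
\begin{equation}\label{eq:chi}
\KL(Q_c\|P_c)\le\E\ip{v^c}p^2\le\sum_xp_x\E(v^c_x)^2 .
\end{equation}
So (a) and~\eqref{eq:tau} give $\E\Phi=O(\Lambda^{-10})$. By Markov's inequality, $\Theta\le\Lambda^{-7}$ and $\Phi\le\Lambda^{-9}$ except with probability $O(1/\Lambda)$. Assume these two bounds.

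Since $G_c-\widetilde Q_c=\ip{e^c}pP_c$, we can telescope:
\[\bigotimes_cG_c-\bigotimes_c\widetilde Q_c=\sum_c\Big(\bigotimes_{c'<c}G_{c'}\Big)\otimes\ip{e^c}pP_c\otimes\Big(\bigotimes_{c'>c}\widetilde Q_{c'}\Big).\]
In term $c$, consider the product of the factors with $c'\ne c$. By the triangle inequality and Pinsker's inequality, it is within $\Theta+2\sqrt\Phi$ of $\bigotimes_{c'\ne c}P_{c'}$ in $\|\cdot\|_1$. Making this replacement in every term costs at most $\Theta(\Theta+2\sqrt\Phi)=O(\Lambda^{-11.5})$.

After the replacement, merging the group maps term $c$ to a signed measure on states. Its norm is $\E|\E[\ip{e^c}p\mid Y]|$, where the pair $(Z,Y)$ is distributed, jointly with $\Pi_c$, as $Z_{j+1}$. Conditioning on $Z$ as well can only increase this quantity. It is therefore at most
\[\sum_xp_x\,\E\big|\E[\chi_x\mid Z_{j+1}]-\E[\chi_x\mid Z_j]\big| ,\]
whose expectation over $p$ is bounded by~\eqref{eq:forget}.

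Given $(\omega,p)$, the groups are independent, so their distances add. The expected total variation distance between the two sequences of group states is at most
\[O(1/\Lambda)+\Lambda^{11}\cdot O(\Lambda^{-11.5})+r\cdot O\Big(\theta\sqrt{\log n/\Lambda^7}\Big)=O\Big(\sqrt{\log n/\Lambda}\Big)=o(1).\]
The root is computed from the group states. This proves (c), and with it Theorem~\ref{thm:lin}.\qed

\section{Main Results}\label{sec:main}

\subsection{Optimal Space for Heavy Hitters}

\begin{theorem}\label{thm:hh}
Fix $\gamma\in(0,1/2)$. Let $n^{-1/2+\gamma}\le\eps\le1/2$ and $6\log n\le D\le n$. The least size of a mergeable summary that solves $\eps$-HeavyHitters at depth $D$ is
\[\Theta(\eps^{-2}\log n\log D)\]
bits, where the constants depend only on $\gamma$. For unrestricted merge trees it is $\Theta(\eps^{-2}\log^2n)$ bits.
\end{theorem}
\begin{proof}
A tree with at most $n$ leaves has depth at most $n$, so the second claim is the case $D=n$. The upper bound is Theorem~\ref{thm:round}.

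For the lower bound, let $\Lambda$ be the largest power of two that is at most $n^{\gamma/20}$. Let $H$ be the largest power of two that is at most $\min(D/2,\Lambda^2)$, and put $J=\log H-1=\Omega(\log D)$. Set $N=r/(1000\eps^2)$. Since $r\le n^\gamma$, we have $rN\le n/1000$. If $rS/N>\Lambda$, then $S>\eps^{-2}\Lambda/1000$ and we are done. Otherwise Theorem~\ref{thm:lin} applies.

Choose $x^*$ uniformly in $[n]$. Let the signal be $1/8$ at $x^*$ and zero elsewhere. With probability $1-o(1)$, event~\eqref{eq:typ} holds and the number $s$ of planted copies is at least $r/9$. In that case the tree has depth at most $D$, and
\[\eps\|f\|_2\le\eps s+1.2\,\eps\sqrt{rN}\le s/2+0.04r\le s\le f_{x^*}.\]
So the list contains $x^*$ with probability at least $2/3-o(1)$. By (c), it does so with probability at least $1/2$ in the linear experiment.

In that experiment, let $\zeta$ be the sequence of draws of all sites. The list has at most $4n^{1-2\gamma}$ items, so Fano's inequality gives
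\[I(x^*;\zeta\mid\omega)\ge\tfrac12\ln(n^{2\gamma}/4)-\ln2=\Omega(\log n).\]
On the other hand, the draws are independent given $(\omega,x^*)$. By~\eqref{eq:chi} and (a),
\[I(x^*;\zeta\mid\omega)\le\sum_{c=1}^r\E\,\KL(Q_c\|P_c)\le\frac{32rS}{JN}=O\Big(\frac{\eps^2S}{J}\Big).\]
Hence $S=\Omega(\eps^{-2}J\log n)$.
\end{proof}

For constant $\eps$, BPTree uses $O(\log n)$ bits, while every mergeable summary needs $\Omega(\log^2n)$.

\subsection{From Mergeable Summaries to Linear Sketches}

For an injection $\iota:[d]\to[n]$ and $g\in\R^d$, let $\iota(g)\in\R^n$ have entry $g_i$ at $\iota(i)$ and zeros elsewhere.

\begin{theorem}\label{thm:linear}
Fix any mergeable summary of $S$ bits. Let $d\ge1$ and $\eta,\delta\in(0,1]$ satisfy $Sd/\eta^2\le n^{1/50}$. There are a scale $\sigma>0$ and a linear sketch on $\R^d$ with
\[O\Big(1+\frac{S}{\delta^2\eta^2\log n}\Big)\]
rows, with the following property. For every $g\in\R^d_{\ge0}$ with $\|g\|_2\le1$, the decoder's output is within total variation distance $\delta+o(1)$ of a triple $(\omega,\iota,M)$ in which:
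\begin{enumerate}
\item $\iota$ is a uniformly random injection from $[d]$ to $[n]$;
\item $M$ is the root state, computed with shared string $\omega$, of a random merge tree that is independent of $\omega$;
\item with probability $1-o(1)$, this tree has at most $n$ leaves and frequency vector $\sigma\iota(g)+z$, where $\|z\|_2\le2\eta\sigma$ and $\|z\|_\infty\le\sigma n^{-1/6}$.
\end{enumerate}
\end{theorem}

Thus any question that the summary answers, and that tolerates the perturbation $z$, can be answered from the sketch. The norm of $g$ need not be known in advance. Further Gaussian rows estimate it, and the decoder can rescale the measurements afterwards.

The proof uses the following consequence of rotation invariance.

\begin{lemma}\label{lem:gauss}
Let $A$ be an $m\times r$ matrix and $\Gamma$ a vector in $\R^r$, all with independent standard Gaussian entries. For $h\in\R^r$, put $y=Ah$ and $\rho=\|y\|_2^2/m^2$. Then
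\[A^{\top}y/m+\sqrt{(1-\rho)_+}\;\Gamma\]
is within total variation distance $O(\|h\|_2/\sqrt m)$ of $\mathcal N(h,I)$.
\end{lemma}
\begin{proof}
We may assume that $h$ is a nonnegative multiple of the first basis vector. Condition on the first column $A_1$ of $A$, which determines $y$ and $\rho$. If $\rho\le1$, coordinates $2,\dots,r$ are independent Gaussians with mean zero and variance $\rho+(1-\rho)=1$. The first coordinate is independent of them, with mean $\|h\|_2\|A_1\|_2^2/m$ and variance $1-\rho$. The conditional distance is therefore
\[O\big(\|h\|_2\,\big|\|A_1\|_2^2/m-1\big|+\rho\big).\]
This bound also holds trivially when $\rho>1/2$. Its expectation is $O(\|h\|_2/\sqrt m+\|h\|_2^2/m)$, and the distance never exceeds $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $\Lambda$ be the largest power of two that is at most $n^{1/40}$. Set
\[H=\Lambda^2,\qquad J=\log\Lambda,\qquad\sigma=\frac r{8\sqrt d},\qquad N=\frac{\eta^2\sigma^2}{r},\qquad p=\frac{\iota(g)}{8\sqrt d}.\]
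Then $p$ is a signal with $\E p_x\le1/n$. Also $rN\le n/64$, and $rS/N=64Sd/\eta^2\le\Lambda$ for large $n$. So Theorem~\ref{thm:lin} applies.

Let $M$ be the root of the planted experiment. The vector of planted counts has mean $rp=\sigma\iota(g)$, and its variances sum to at most $r$. It is thus within $\sqrt{r\Lambda}=\Lambda^{10.5}$ of its mean in $\ell_2$, with probability $1-o(1)$. Since $\sigma\ge\eta\sigma=\sqrt{rN}\ge\Lambda^{19.5}$, item~3 follows from~\eqref{eq:typ}. By (c), it remains to simulate the linear experiment.

\emph{The sketch.} Draw $\omega$ and $\iota$. For each site $c$, draw two independent points $\zeta_c,\zeta'_c$ from $P_c$. Put
\[\Delta_c=v^c(\zeta_c)-v^c(\zeta_c'),\qquad h_c=\ip{\Delta_c}p,\qquad h^\perp_c=h_c-\|p\|_1\avg_x\Delta_{c,x}.\]
Both $\|p\|_1$ and $h^\perp$ are linear in $g$, because $g\ge0$. The sketch stores $\|p\|_1$ and $A(\sqrt{\pi/2}\,h^\perp)$, where $A$ is an $m\times r$ Gaussian matrix.

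\emph{The decoder.} Using Lemma~\ref{lem:gauss}, it draws an approximate sample of $\mathcal N(\sqrt{\pi/2}\,h^\perp,I)$. It adds $\sqrt{\pi/2}\,(h-h^\perp)$, which it knows from $\|p\|_1$. Site $c$ takes $\zeta_c$ if coordinate $c$ of the result is positive, and $\zeta_c'$ otherwise. The decoder merges the chosen states and outputs the root, together with $\omega$ and $\iota$.

\emph{An ideal decoder is exact.} We have $|h_c|\le3/4$. Suppose that each site independently took $\zeta_c$ with probability $(1+h_c)/2$. By symmetry, and since $v^c$ has mean zero, the chosen point would equal $\zeta$ with probability
\[2P_c(\zeta)\,\E_{\zeta'}\frac{1+\ip{v^c(\zeta)-v^c(\zeta')}p}{2}=P_c(\zeta)\big(1+\ip{v^c(\zeta)}p\big)=Q_c(\zeta).\]
This is the linear experiment. The actual decoder differs from the ideal one in two ways.

\emph{The Gaussian sample is approximate.} Let $a\in\R^n$ have coordinates that sum to zero. Its entries at two distinct random positions have nonpositive covariance. Since $p\ge0$, it follows that $\E_\iota\ip ap^2\le\|p\|_2^2\avg_xa_x^2$. Apply this to the centered version of $\Delta_c$, and use (a):
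\[\E\|h^\perp\|_2^2\le r\cdot\frac1{64d}\cdot\frac{64S}{JN}=\frac{64S}{J\eta^2}.\]
By Lemma~\ref{lem:gauss}, some $m=O(1+S/(\delta^2\eta^2J))$ makes the expected error at most $\delta$.

\emph{The signs are slightly biased.} The sign of an $\mathcal N(\sqrt{\pi/2}\,h_c,1)$ variable has mean $h_c+O(|h_c|^3)$, and this mean is at most $3/4$ in absolute value. The divergence between the real and the ideal choices is therefore $O(\sum_ch_c^6)$. By (a) and~\eqref{eq:chi}, $\sum_c\E h_c^2\le64rS/N\le64\Lambda$. By (b) with $k=150$ and Markov's inequality, $\Pr[|h_c|>\Lambda^{-1/3}]=O(\Lambda^{-25})$. Hence
\[\sum_c\E h_c^6\le64\Lambda\cdot\Lambda^{-4/3}+r\cdot O(\Lambda^{-25})=o(1).\]
Pinsker's inequality completes the proof.
\end{proof}

\section{Extensions and Applications}\label{sec:ext}

\subsection{Point Queries and Interval Queries}

\begin{corollary}
Fix $\gamma>0$ and let $n^{-1/2+\gamma}\le\eps\le1/8$. A mergeable summary that, with probability $2/3$, estimates all frequencies within $\eps\|f\|_2$ needs $\Omega(\eps^{-2}\log^2n)$ bits. The same holds for summaries that answer frequency queries over time intervals chosen at query time, where $f$ is the frequency vector of the whole window.
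\end{corollary}
\begin{proof}
List the $\lfloor1/(4\eps^2)\rfloor$ items with the largest estimates. An item of frequency at least $4\eps\|f\|_2$ can be tied or outranked only by items of frequency at least $2\eps\|f\|_2$. Including the item itself, there are at most $1/(4\eps^2)$ of these. So the list solves $4\eps$-HeavyHitters, and Theorem~\ref{thm:hh} applies. For intervals, give all elements the same timestamp and query the whole window.
\end{proof}

Count Sketch matches the first bound. The second bound applies to any $\ell_2$ version of the distributed scheme of~\cite{BFS} whose merged structures keep their size and can be merged again.

\subsection{Higher Norms}

\begin{corollary}
Fix $q>2$. A mergeable summary that, with probability $2/3$, lists $O(1)$ items including every $x$ with $f_x\ge\|f\|_q/2$ needs $\Omega(n^{1-2/q}\log^2n)$ bits, and this is tight.
\end{corollary}
\begin{proof}
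Take $N=n/(10r)$. By Chebyshev's inequality, $\|z^0\|_q\le Cn^{1/q}$ with probability $1-o(1)$, where $C$ depends only on $q$. Let $\Lambda$ be the least power of two with $r/9\ge Cn^{1/q}$. Put $H=\Lambda^2$ and $J=\log\Lambda$. If $rS/N>\Lambda$, we are done. Otherwise, plant one item as in the proof of Theorem~\ref{thm:hh}. It satisfies $f_{x^*}\ge\|f\|_q/2$ with probability $1-o(1)$. The same two information bounds give $rS/(JN)=\Omega(\log n)$, and $N/r=\Theta(n^{1-2/q})$.

For the upper bound, note that $\|f\|_2\le n^{1/2-1/q}\|f\|_q$ and use Count Sketch with $\eps=n^{1/q-1/2}/8$.
\end{proof}

\subsection{Supporting Deletions}

A linear sketch handles deletions, so Theorem~\ref{thm:linear} adds them to a summary that never had them. For example, suppose that a summary of $S$ bits answers all point queries within $\eps\|f\|_2$. Take $\eta=1$ and a small constant $\delta$. For $Sd\le n^{1/50}$, we obtain a real linear sketch with $O(1+S/\log n)$ rows that estimates every coordinate of a nonnegative unit vector in $\R^d$ within $3\eps+n^{-1/6}$. Its success probability is lower by at most $\delta+o(1)$. Conversely, lower bounds on the dimension of linear sketches for nonnegative inputs, for problems that tolerate the perturbation, become lower bounds in bits for mergeable summaries, with an additional factor of $\log n$.

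\section{Discussion}\label{sec:disc}

For $\ell_1$ error, a mergeable summary can be as small as a streaming one. We proved that for $\ell_2$ error it must be as large as a linear sketch, and we determined how the cost grows with the depth of the merge tree. Misra--Gries is consistent with Theorem~\ref{thm:linear}: the perturbation has small $\ell_2$ norm, but its $\ell_1$ norm dwarfs that of the input, so an $\ell_1$ guarantee says nothing about the perturbed data.

Three limits of our results remain. First, Step~4 uses that all groups behave alike, which holds because a site does not know which group it will join. We do not know the cost when the whole tree is known in advance. Second, Theorem~\ref{thm:linear} produces a real-valued sketch for nonnegative inputs and loses a polynomial factor in the dimension. It is therefore most informative for problems with polylogarithmic space. Third, Theorem~\ref{thm:hh} does not cover $\eps=n^{-1/2+o(1)}$.

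\begin{thebibliography}{99}\small
\bibitem{ACH} P.~K. Agarwal, G.~Cormode, Z.~Huang, J.~M. Phillips, Z.~Wei, and K.~Yi. Mergeable summaries. \emph{ACM Trans. Database Syst.}, 2013.
\bibitem{BHO} L.~P. Barnes, Y.~Han, and A.~\"Ozg\"ur. Lower bounds for learning distributions under communication constraints via Fisher information. \emph{JMLR}, 2020.
\bibitem{BFS} R.~Ben Basat, R.~Friedman, and R.~Shahout. Stream frequency over interval queries. arXiv:1804.10740, 2018.
\bibitem{BGW} M.~Braverman, S.~Garg, and D.~P. Woodruff. The coin problem with applications to data streams. In \emph{FOCS}, 2020.
\bibitem{BZ} M.~Braverman and O.~Zamir. Optimality of frequency moment estimation. In \emph{STOC}, 2025.
\bibitem{BPTree} V.~Braverman, S.~R. Chestnut, N.~Ivkin, J.~Nelson, Z.~Wang, and D.~P. Woodruff. BPTree: an $\ell_2$ heavy hitters algorithm using constant memory. In \emph{PODS}, 2017.
\bibitem{BCIW} V.~Braverman, S.~R. Chestnut, N.~Ivkin, and D.~P. Woodruff. Beating CountSketch for heavy hitters in insertion streams. In \emph{STOC}, 2016.
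\bibitem{CCF} M.~Charikar, K.~Chen, and M.~Farach-Colton. Finding frequent items in data streams. \emph{Theor. Comput. Sci.}, 2004.
\bibitem{MUD} J.~Feldman, S.~Muthukrishnan, A.~Sidiropoulos, C.~Stein, and Z.~Svitkina. On distributing symmetric streaming computations. \emph{ACM Trans. Algorithms}, 2010.
\bibitem{FSW} S.~Feng, W.~Swartworth, and D.~P. Woodruff. Tight bounds for heavy-hitters and moment estimation in the sliding window model. arXiv:2504.21175, 2025.
\bibitem{Ivkin} N.~Ivkin, R.~Ben Basat, Z.~Liu, G.~Einziger, R.~Friedman, and V.~Braverman. I know what you did last summer: network monitoring using interval queries. In \emph{SIGMETRICS}, 2020.
\bibitem{JW} R.~Jayaram and D.~P. Woodruff. Towards optimal moment estimation in streaming and distributed models. In \emph{APPROX}, 2019.
\bibitem{JLY} C.~Jiang, Y.~Liu, and H.~Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. Preprint, 2026.
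\bibitem{JST} H.~Jowhari, M.~Sa\u{g}lam, and G.~Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. In \emph{PODS}, 2011.
\bibitem{KP} J.~Kallaugher and E.~Price. Separations and equivalences between turnstile streaming and linear sketching. In \emph{STOC}, 2020.
\bibitem{KPW} A.~Kamath, E.~Price, and D.~P. Woodruff. A simple proof of a new set disjointness with applications to data streams. In \emph{CCC}, 2021.
\bibitem{LNW} Y.~Li, H.~L. Nguyen, and D.~P. Woodruff. Turnstile streaming algorithms might as well be linear sketches. In \emph{STOC}, 2014.
\bibitem{MG} J.~Misra and D.~Gries. Finding repeated elements. \emph{Sci. Comput. Program.}, 1982.
\bibitem{PW} E.~Price and D.~P. Woodruff. $(1+\eps)$-approximate sparse recovery. In \emph{FOCS}, 2011.
\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.
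\bibitem{SWZ} W.~Swartworth, D.~P. Woodruff, and S.~Zhou. High probability streaming lower bounds for $F_2$ estimation. arXiv:2609.17286, 2026.
\end{thebibliography}

\end{document}
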